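# A polynomial Boone–Higman theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finitely generated group with decidable word problem embeds in a finitely presented simple group whose word problem is polynomial-time Turing equivalent to its own. The Dehn function of the simple group can be controlled at the same time. This gives an algebraic characterization of NP ∩ coNP. We prove the corresponding results for congruence-free monoids, and so establish the Boone–Higman conjecture for monoids.

## 1. Introduction

Birget's work on the Thompson–Higman groups and the congruence-free monoids $M_{k,1}$ [B1, B2] seeks algebraic counterparts of complexity classes. Three embedding theorems are known for the word problem $\mathrm{WP}(G)$ of a finitely generated group $G$.

- It is recursively enumerable iff $G$ embeds in a finitely presented group (Higman [H]).
- It is in NP iff $G$ embeds in a finitely presented group with polynomially bounded Dehn function (Birget, Olshanskii, Rips and Sapir [BORS]).
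- It is decidable iff $G$ embeds in a finitely presented simple group. This conjecture of Boone and Higman [BH] was proved in 2026 by OpenAI [O1], who also obtained overgroups of type $F_\infty$ [O2].

We prove the polynomial version of the third theorem. This needs a different construction. The simple groups of [O1] are twisted Brin–Thompson groups. They contain $2V$, whose word problem is coNP-complete [B3]. So their word problems are coNP-hard whatever $G$ is, and none has polynomial Dehn function unless NP = coNP. Polynomial Dehn bounds were known for particular infinite simple groups, such as $T$, $V$ and the Burger–Mozes groups; see [Z].

Write $\delta_H$ for the Dehn function of $H$. For a finitely generated simple group $H$, define the *simplicity function* $\sigma_H(n)$ to be the least $N$ such that, for every $g\ne1$ of length at most $n$, each generator is a product of at most $N$ conjugates of $g^{\pm1}$ by elements of length at most $N$. Write $\mathsf P^G$ for polynomial time with oracle $\mathrm{WP}(G)$.

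**Theorem A.** *Let $G$ be a finitely generated group. Suppose $\mathrm{WP}(G)$ and its complement are accepted in nondeterministic time $T$, where $T$ is nondecreasing and $T(n)\ge n$. Then $G$ embeds in a finitely presented simple group $G^*$ such that, for some constant $C$:*

*(a) $\mathrm{WP}(G^*)\in\mathsf P^G$;*

*(b) $\delta_{G^*}(n)\le T(Cn^C)^C$;*

*(c) $\sigma_{G^*}(n)\le Cn^C$.*

Every group with decidable word problem satisfies the hypothesis for some $T$.

**Corollary B.** *A finitely generated group has word problem in NP ∩ coNP iff it embeds in a finitely presented simple group with polynomially bounded Dehn function and simplicity function.*

**Corollary C.** *Every decidable language is polynomial-time Turing equivalent to the word problem of a finitely presented simple group. In particular, there are such groups with PSPACE-complete and with EXPTIME-complete word problem.*

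The monoid version of the conjecture was studied in [Ma, CMU], and is described in [BBMZ] as apparently much more difficult than its analogues for several other structures. Maltcev [Ma] proved it for finite semigroups.

**Theorem D.** *Let $M$ be a finitely generated monoid satisfying the hypothesis of Theorem A. Then $M$ embeds in a finitely presented monoid $N$ with zero, $0\ne1$, satisfying the analogues of (a) and (b), and:*

*(c′) for distinct $X,X'\in N$ there are $A,B\in N$, of length polynomial in $|X|+|X'|$, with $\{AXB,AX'B\}=\{0,1\}$.*

*In particular, every finitely generated monoid with decidable word problem embeds in a finitely presented congruence-free monoid.*

**Method.** We turn a computation into a family of relations that are vacuous on invalid inputs. The family is the image of the relators of a small cancellation group $P$, which depends only on the size of an alphabet. We let $P$ act self-similarly, so that one of its relators implies the whole family.

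The simple group is a Röver–Nekrashevych type group [N] over an infinite alphabet. We borrow Post's encoding of computations, the mitosis of Baumslag, Dyer and Heller [BDH], substitutional presentations in the style of Lysenok and Bartholdi, and Higman's double commutator trick. Proving a relator central by means of an unused index, and then killing it, is familiar from Steinberg groups and also occurs in [O1].

The proof uses none of the three embedding theorems above. It uses the following published facts.

- Dehn's algorithm for $C'(1/6)$ presentations, and the normal form theorems for HNN extensions and amalgams [LS].
- Finite presentability and Dehn functions pass to subgroups of finite index.
- Thompson's group $F$ has quadratic Dehn function [G], and its word length is comparable to the number of carets in a reduced tree diagram [BCS].

Maps compose from right to left, and $[a,b]=aba^{-1}b^{-1}$. A word is *trivial* if it represents $1$. The constant $C$ may change from line to line.

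## 2. Ingredients

### Computations

**Lemma 1.** *Let $L\subseteq A^*$ be accepted in nondeterministic time $t(n)\ge n$. There are a finite set $D$, homomorphisms $\alpha,\beta:D^*\to\{0,1\}^*$ and $\pi:D^*\to A^*$, and binary words $\alpha_0,\beta_0$ with the following property. Call $w\in D^*$* valid *if*
$$\alpha_0\,\alpha(w)=\beta(w)\,\beta_0 .$$
*Then $L=\{\pi(w):w\text{ valid}\}$. Each $g\in L$ is $\pi(w)$ for a valid $w$ of length polynomial in $t(|g|)$.*

*Proof.* Take a nondeterministic one-tape machine with a write-only output. From a configuration $q_0$ it guesses $g$, verifies $g\in L$, prints $g$, erases its tape, and halts in a fixed configuration $q_1$. It reaches $q_1$ in no other way. Write configurations as words with one state letter, and moves as rewriting rules with one state letter on each side.

Let $D$ consist of the rules, the non-state letters, and a separator $\#$. On a rule, $\beta$, $\alpha$ and $\pi$ give its left side, right side and output. Other letters are fixed by $\alpha,\beta$ and erased by $\pi$. Put $\alpha_0=q_0\#$ and $\beta_0=\#q_1$.

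Write $w=w_1\#\cdots\#w_k$ with no $\#$ in any $w_i$. Then $w$ is valid iff
$$\beta(w_1)=q_0,\qquad \alpha(w_i)=\beta(w_{i+1})\ (i<k),\qquad \alpha(w_k)=q_1 .$$
By induction each $\beta(w_i)$ is then a configuration, so $w_i$ contains exactly one rule. Thus valid words are exactly the histories of successful computations. Finally, encode letters by binary words of a fixed length. ∎

### A universal family of relators

For a set $D$, take generators $y_i$ and $a^{(i)}$, for $a\in D$ and $1\le i\le32$. For $w\in D^*$ let $w^{(i)}$ be its copy in the $i$th alphabet. Put
$$B_i=y_iw^{(i)},\qquad \rho_w=B_1B_2^{-1}B_3B_4^{-1}\cdots B_{31}B_{32}^{-1}.$$
Let $P_D$ be the group with all the $\rho_w$ as relators.

Let $\varphi_a$ be the substitution $y_i\mapsto y_ia^{(i)}$ that fixes the other generators. Let $\nu$ replace each index $i$ by $33-i$. As words,
$$\varphi_a(\rho_w)=\rho_{aw},\qquad \nu(\rho_w)=\rho_w^{-1}.\tag{1}$$
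So these substitutions define endomorphisms of $P_D$. The involution $\nu$ commutes with each $\varphi_a$. A composite of $k$ maps of the form $\varphi_a$ or $\varphi_a\nu$ sends a generator to a word of length at most $k+1$.

Let $\bar P=P_{\mathbb Z}\rtimes\mathbb Z$, where $\mathbb Z$ shifts the alphabet. This group is finitely generated. It contains $P_D$ for every $D\subset\mathbb Z$, because erasing the other letters retracts $P_{\mathbb Z}$ onto $P_D$.

**Lemma 2.** *The presentation of $P_D$ satisfies $C'(1/6)$. A trivial word of length $n$ is a product of at most $n$ conjugates of relators $\rho_w^{\pm1}$ with $|w|\le n$. The word problem of $\bar P$ is in polynomial time.*

*Proof.* Take a subword of a cyclic permutation of $\rho_w^{\pm1}$ that is longer than two blocks. It contains a whole block together with a letter on each side. This determines $w$, the sign and the position. So a piece of $\rho_w$ has length at most $|\rho_w|/16$.

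Dehn's algorithm gives the second assertion. It runs in polynomial time, since $w$ can be read off from any subword containing more than half of a relator. For $\bar P$, first move the shift letters to one end. ∎

### The groups $\Gamma$ and $\Lambda$

Let $F_2$ be free of rank two. Put $\Gamma_0=G\times\bar P\times F_2$ and
$$\Gamma_1=\langle\,\Gamma_0\times\Gamma_0,\ s,\ d\mid s(g,1)s^{-1}=(1,g),\ \ d(g,1)d^{-1}=(g,g)\,\rangle,$$
$$\Gamma=\langle\,\Gamma_1,\ m\mid m^2=1,\ msm=s^{-1},\ mdm=d^{-1}\,\rangle .$$
The subgroup $\langle s,d\rangle$ is a free retract of $\Gamma_1$, and $\Gamma$ is an amalgam over it. Identify $\Gamma_0$ with $\Gamma_0\times1$. The relations show that $\Gamma_0\le[\Gamma,\Gamma]$ and that $\Gamma$ has finite abelianization. Generate $\Gamma$ by $s,d,m$ and finite generating sets of the direct factors, using a free basis for $F_2$.

**Lemma 3.** *$\mathrm{WP}(\Gamma)\in\mathsf P^G$. A trivial word of length $n$ can be reduced to the empty word by polynomially many uses of a fixed finite set of relations and of trivial $\Gamma_0$-words of length $O(n)$.*

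*Proof.* In $\Gamma_1$, store each base syllable as a pair of words $(u,v)$, of weight $\max(|u|,|v|)$. A Britton reduction tests one of $u=1$, $v=1$, $u=v$. It then replaces the pair by one of $(u,1)$, $(v,1)$, $(1,u)$, $(u,u)$. The total weight never increases. Trivial words of the second factor are $s$-conjugates of trivial words of the first. This proves both claims for $\Gamma_1$.

A trivial word containing $m$ has a subword $mum$, where $u$ is an $m$-free word representing an element of $\langle s,d\rangle$. To test membership, compare $u$ in $\Gamma_1$ with its image under the retraction. Replacing $u$ by that image and cancelling the two letters $m$ shortens the word. ∎

Write $o$ for the identity of $\Gamma$ regarded as a point. Let $\Lambda$ be the permutation group of $\Gamma\sqcup\{e_1,e_2\}$ generated by the left translations of $\Gamma$ and the transpositions $\tau_i=(o\ e_i)$.

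A word in $\Lambda$ can be rewritten as a product of transpositions $(\gamma\ e_i)$ times a translation. Since $\Gamma$ is infinite, it is trivial iff both parts are. So $\mathrm{WP}(\Lambda)\in\mathsf P^G$. By guessing and verifying the oracle answers, we can accept $\mathrm{WP}(\Lambda)$ in nondeterministic time $T(Cn^C)^C$.

Apply Lemma 1 to $\mathrm{WP}(\Lambda)$. Regard $D$ as a subset of $\mathbb Z$, and $\{0,1\}^*$ as a submonoid of $F_2\le\Gamma$. Put $P=P_D$, and let $\iota:P\to\Gamma$ be the inclusion. There is no circularity here, since $\Gamma$ contains every $P_D$.

## 3. The group and its word problem

### The action

Let $\Xi=\Gamma\sqcup E$, where the finite set $E$ consists of

- $e_1,e_2$;
- *branch letters* $\varphi_a$ and $\varphi_a\nu$, for $a\in D$;
- *leaf letters* $\theta,\ \theta\nu,\ \iota,\ \iota\nu$.

The group $\Lambda$ acts on $\Xi^*$ through the first letter, fixing branch and leaf letters. For a permutation $f$ of $\Xi^*$, let $f[u]$ send $uz$ to $uf(z)$ and fix everything not beginning with $u$.

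For $w\in D^*$ put
$$\kappa_w=\alpha_0\alpha(w)\cdot\beta_0^{-1}\cdot\beta(w)^{-1},\qquad R_w=\big[\,\kappa_w\,\pi(w)[o]\,\kappa_w^{-1},\ \tau_1\,\big].$$
Then **$R_w$ acts trivially for every $w$.** If $w$ is valid, then $\pi(w)=1$ in $\Lambda$. Otherwise $\kappa_w\ne1$, and the two entries of the commutator have disjoint supports.

The word $R_w$ is a product of 16 factors $(c\,h(w))^{\pm1}$, where the word $c$, the homomorphism $h$ and the sign do not depend on $w$. Assign the $j$th factor to block $2j-1$ or $2j$ according to its sign, and send the other block to the empty word. This defines a substitution $\theta$ with $\theta(\rho_w)=R_w$. It induces a homomorphism $P\to\langle\Lambda,\Lambda[o]\rangle$.

Each branch or leaf letter $\psi$ now names a homomorphism on $P$, given by a fixed substitution on words. Write $p|_\psi$ for the image of $p$. Define an action of $P$ on $\Xi^*$ recursively by
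$$p(\psi z)=\psi\;p|_\psi(z),$$
with all other words fixed. It is faithful, because $p$ sends the word $\iota o$ to the word with letters $\iota$ and $\iota(p)$. The groups $P$, $\Lambda$ and $\Lambda[o]$ act by tree automorphisms that never change or create a branch letter.

A *node* is an element of $\{1,\dots,6\}\times\Xi^*$. The six trees are called *sheets*, and are named by their roots. The *size* of a node is its depth plus the lengths of the words representing its letters from $\Gamma$. The *cone* at $u$ is $u\Xi^*$.

A permutation $g$ is *rigid on $u$* if $g(uz)=g(u)z$ for all $z$. For prefix-incomparable nodes $u,v$, the *swap* $(u\ v)$ exchanges $uz$ and $vz$ for all $z$.

Let $S$ be the permutation group with the following finitely many *basic generators*, for sheets $i\ne j$:
$$(i\ j),\qquad (i\xi\ \ j)\ \ (\xi\in E\cup\{o\}),\qquad \gamma[i],\qquad p[i].$$
Here $\gamma$ and $p$ range over the generators of $\Gamma$ and $P$ and their inverses. Each basic generator *uses* the one or two sheets in its name. Let $S_0$ be generated by the first three kinds.

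For $\xi\in\Gamma$ we have $(i\xi\ j)=\xi[i]\,(io\ j)\,\xi[i]^{-1}$. The element $(i\ k)(i\xi\ k)$ sends $i\xi z$ to $iz$. A product of such elements carries any node $u$ of sheet $i$ rigidly to $i$. Conjugating $(i\ j)$ by it gives a word for $(u\ j)$ whose length is linear in the size of $u$. This word uses only $i$, $j$ and one arbitrary *scratch sheet* $k$. If $j$ contains neither $u$ nor $v$, then
$$(u\ v)=(u\ j)(v\ j)(u\ j),\qquad f[u]=(u\ j)\,f[j]\,(u\ j).\tag{2}$$
So all swaps and all $\gamma[u]$ have $S_0$-words of linear length using at most four sheets. This includes $\tau_i[u]=(uo\ \ ue_i)$.

### Marked nodes

A basic generator changes the depth of a node by at most one. At depth $k$ it increases the size by $O(k+1)$. So words can be evaluated on nodes in $\mathsf P^G$.

Let $W=x_n\cdots x_1$ be a word in the basic generators, and put $g_t=x_t\cdots x_1$. Call a node $v$ *marked* if $g_t(v)$ is a root for some $0\le t\le n$. The set $\mathcal M$ of marked nodes has at most $n+6$ elements and is computable in $\mathsf P^G$.

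**Lemma 4.** *If $v$ is unmarked and has parent $u$, then $g_t(v)$ has parent $g_t(u)$ for all $t$. Each set $g_t(\mathcal M)$ is closed under taking parents.*

*Proof.* Only $(i\xi\ j)$ changes the parent relation. It makes one child of the root $i$ into a root, and attaches a former root in its place. So a node gains or loses a parent only when it stops or starts being a root, and that parent is then a root. Both claims follow. ∎

Suppose $W$ is an $S_0$-word. For $v\in\mathcal M$, let $z_v\in\Gamma$ be the product of the $\gamma$ over the letters $\gamma[i]$ applied while $v$ sits at the root $i$. If $v\xi$ is unmarked, Lemma 4 gives $W(v\xi z)=W(v)\,z_v(\xi)\,z$. Hence
$$W=1\iff W\text{ fixes every }v\in\mathcal M\text{ and every }z_v=1.\tag{3}$$

For general words we use the following identities, where $p,q$ are words in $P$.

- **(M1)** $p[u]=\prod_\psi p|_\psi[u\psi]$, the product being over all branch and leaf letters.
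- **(M2)** $b\,p[u]=p[b(u)]\,b$, if $b$ is a swap or some $\gamma[v]$, and $b$ is rigid on $u$.
- **(M3)** $p[u]\,q[u]=(pq)[u]$, and $p[u]$ commutes with $q[v]$ if $u,v$ are incomparable.

Let $\mathcal C$ be the set of unmarked nodes $v\psi$ with $v$ marked and $\psi$ a branch letter. These nodes are pairwise incomparable.

**Lemma 5.** *By polynomially many moves (M1)–(M3) on data of polynomial size, computable in $\mathsf P^G$, one obtains*
$$W=b\prod_{c\in\mathcal C}p_c[c],$$
*where each $p_c\in P$, and $b$ is an $S_0$-word rigid on every $c\in\mathcal C$.*

*Proof.* By Lemma 4, $g_t(\mathcal C)$ consists of the branch-letter children of nodes of $g_t(\mathcal M)$ that lie outside $g_t(\mathcal M)$. Follow these nodes through the word. They are never roots, so the $S_0$-letters of $W$ are rigid on them.

Suppose $x_{t+1}=p[i]$. Apply (M1) at each node $u\in g_t(\mathcal M)$ consisting of $i$ followed by branch letters. There are $O(n)$ such nodes, and all resulting words $p|_{\psi_1\cdots\psi_k}$ have length $O(n)$. The remaining $P$-factors sit at nodes of $g_t(\mathcal C)$.

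The leaf factors are products of letters $\gamma[v]$ and $\tau_j[v]$, with $v=u\ell$ or $v=u\ell o$ for a leaf letter $\ell$. Such a letter is rigid on every node that is not a prefix of $v$. A node we are following ends in a branch letter, so it could be a prefix of $v$ only by being a prefix of $u$. But the prefixes of $u$ lie in $g_t(\mathcal M)$, and every factor of the expansion fixes them.

Thus every $S_0$-factor is rigid on the nodes we follow. Move all $P$-factors to the right by (M2) and collect them by (M3). ∎

**Proposition 6.** *$\mathrm{WP}(S)\in\mathsf P^G$. A nontrivial word of length $n$ moves some node of size polynomial in $n$.*

*Proof.* We have $W(cz)=b(c)\,p_c(z)$. If some $p_c\ne1$, then $W$ moves $c$ or $c\iota o$. Otherwise $W=b$, and we apply (3) to $b$. If $b\ne1$, it moves one of its marked nodes, or it moves every unmarked child $v\xi$, $\xi\in\Gamma$, of some marked node $v$. Since $\Gamma$ is infinite, such a child can be chosen of polynomial size. ∎

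## 4. The finite presentation and its Dehn function

We measure area with respect to a finite set $R$ of trivial words of $S$, which we enlarge finitely many times. Write $U\approx V$, and call the equality *cheap*, if $UV^{-1}$ has area at most $T(Cn^C)^C$, where $n$ is the total size of the data. Polynomially many cheap steps on data of polynomial size are together cheap. In Lemmas 7 and 8 the areas are polynomial and do not involve $T$.

### Arbitrarily many sheets

Identify a word in $\{e_1,e_2\}^*$ with the midpoint of the corresponding standard dyadic interval. Then $F$ acts on $\Xi^*$ through the maximal prefix in $\{e_1,e_2\}^*$.

It is generated by $f_0$ and $f_0[e_2]$, where $f_0$ is the following rotation:

- $e_1e_2z\mapsto e_2e_1z$;
- $e_1z\mapsto z$, if $z$ does not start with $e_2$;
- $z\mapsto e_2z$, if $z$ does not start with $e_1$.

Checking these three cases, and the sheet $j$, gives
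$$f_0[i]=(i\ j)(i\ \ je_2)(ie_1\ \ je_2)(ie_1\ \ j).$$
So the copy of $F$ on sheet 6 lies in $S_0$. It permutes the cones at the nodes $6uo$, $u\in\{e_1,e_2\}^*$, rigidly.

Call the cone at $\hat k=6e_2^{k-1}o$ the $k$th *spare sheet*. It corresponds to the point $q_k=1-2^{-k}$. Put $J=\{1,\dots,5,\hat1,\hat2,\dots\}$. The *elementary letters* are $(i\ j)$, $(i\xi\ j)$ and $f[i]$, where $i\ne j$ lie in $J$, $\xi\in E\cup\{o\}$, and $f^{\pm1}$ is a generator of $P$, $\Lambda$ or $\Lambda[o]$.

**Lemma 7.** *Fix $K$. One can choose $R$ and words for the elementary letters so that, when all spare indices are at most $N$, these words have length $O(N)$, and every trivial product of at most $K$ of them has area $O(N^2)$.*

*Proof.* For $k_1<\dots<k_r\le N$, some element of $F$ with $O(N)$ carets, and hence of length $O(N)$, sends each $q_j$ to $q_{k_j}$.

Suppose an elementary letter $x$ uses $r\le2$ spare sheets. Let $x^0$ be the same letter with these replaced, in order, by the first $r$ spare sheets. Fix words for the finitely many $x^0$, letting basic generators represent themselves. Represent $x$ by $f_xx^0f_x^{-1}$, with $f_x\in F$ as above, and with $f_x$ empty when $x=x^0$.

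Let $f\in F$ have length $O(N)$ and carry the spare sheets of $x$ to those of a corresponding letter $x'$. Then $f_{x'}^{-1}ff_x$ fixes $q_1,\dots,q_r$. This stabilizer is $F^{r+1}$, and it is undistorted by the caret estimate. So, at area $O(N^2)$, the element becomes a word of length $O(N)$ in the stabilizer's generators. Each of these commutes with $x^0$; put those relations in $R$. Thus $fxf^{-1}=x'$ has area $O(N^2)$.

We can therefore conjugate any trivial product of at most $K$ letters to one whose spare indices are at most $2K$. Put these finitely many products in $R$. ∎

Take $K$ large enough for the relations of bounded length used below, and call them *local relations*. They show, at polynomial cost, that words using disjoint sets of sheets in $J$ commute, and that conjugation by $(i\ j)$ renames sheets. For a word $f$ and a fixed node $v$, we spell $f[v]$ letter by letter.

### Deriving the infinite families

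Say that a word is *central* at a given cost if its commutator with each basic generator has at most that area.

**Lemma 8.** *Let $\psi_1,\dots,\psi_{k-1}$ be branch letters and $\psi_k$ a branch or leaf letter. Put $p_0=\rho_\varepsilon$, where $\varepsilon$ is the empty word, and $p_j=p_{j-1}|_{\psi_j}$. Then $p_k[1]$ is central at cost polynomial in $k$.*

*Proof.* All the $p_j$ have length $O(k)$, and every step below has polynomial cost. Choose distinct sheets $i_0,\dots,i_k,i'\in J$ with indices $O(k)$. Put
$$t_j=(i_{j-1}\psi_j\ \ i_j),\qquad Y_k=t_k,\qquad Y_j=t_jY_{j+1}t_j,\qquad Y=Y_1 .$$

First we show that $Y$ commutes with words on an intermediate sheet $i_j$, $0<j<k$. Let $r=(i_j\ i')$ and $t'=(i_{j-1}\psi_j\ \ i')$. The relation $rt_j=t_jt'$ is local, and $t'$ uses no sheet of $Y_{j+1}$. So $rY_jr=Y_j$. Also $r$ commutes with $t_1,\dots,t_{j-1}$, so $rYr=Y$. After renaming, $rYr$ does not use $i_j$. This proves the claim.

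For a generator $p$ of $P$, it is a local relation that $p[i]\,p|_\psi[j]$ commutes with $(i\psi\ j)$. The same follows for words $p$. Hence $\prod_{j=0}^kp_j[i_j]$ commutes with every $t_j$, and so with $Y$. The factor $p_0[i_0]$ is a local relator, and the intermediate factors commute with $Y$. Therefore $p_k[i_k]$ commutes with $Y$.

Let $Y'$ be $Y$ with $i_k$ renamed $i'$. It does not use $i_k$, so it also commutes with $p_k[i_k]$. Local relations give $YY'Y=(i_k\ i')$. Hence $p_k[i_k]=p_k[i']$.

By renaming, $p_k[1]=p_k[j]$ for all $j\le5$. Each basic generator avoids one of these five sheets, so it commutes with $p_k[1]$. ∎

**Lemma 9.**

1. *If $p$ is a trivial word of $P$, then $p[i]\approx1$.*
2. *If $g$ is a trivial word of $\Lambda$, then $g[1]$ is cheaply central.*
3. *If $g$ is a trivial word of $\Gamma$, then $g[i]\approx1$.*
4. *For distinct $i,j,k\in J$ and distinct $\xi,\eta\in\Xi$, the swaps $(i\xi\ j)$ and $(i\eta\ k)$ commute cheaply.*

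*Proof.* By renaming we may take $i,j,k=1,2,3$.

(1) For every word $p$ of $P$ we have, at polynomial cost,
$$p[1]=\prod_\psi(1\psi\ \ 2)\;p|_\psi[2]\;(1\psi\ \ 2).\tag{4}$$
For generators $p$ these are finitely many relations. They extend to words because factors for different $\psi$ commute letter by letter.

Take $p=\rho_w$. By (1) and Lemma 8, each $\rho_w|_\psi[2]$ is central at polynomial cost, so the swaps in (4) cancel. Order the letters so that $\psi$ and $\psi\nu$ are adjacent. Since $\nu(\rho_w)=\rho_w^{-1}$, the remaining product is freely trivial. Now apply Lemma 2.

(2) Choose a valid $w$ with $\pi(w)=g$ and $|w|\le T(Cn^C)^C$. Then $\kappa_w$ is freely trivial, so $\rho_w|_\theta=R_w$ freely equals $[\,g[o],\tau_1]$. By Lemma 8, $g[1o]\,g[1e_1]^{-1}$ is cheaply central.

Conjugating this word letter by letter by $(1o\ j)$ gives $g[j]\,g[1e_1]^{-1}$. So $g[j]\approx g[1o]$ for $j=2,3$. Thus $g[2]\approx g[3]$, and centrality follows as in Lemma 8.

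(3) We omit the suffix $[1]$. Let $g$ be a trivial word of $\Gamma_0$, with copies $g_1,g_2$ in the two factors. By part 2,
$$g_1\approx dg_1d^{-1}\approx g_1g_2 .$$
So $g_2\approx1$, and $g_1\approx s^{-1}g_2s\approx1$. Now apply Lemma 3.

(4) Conjugating by an element of $\Gamma[1]$ and using part 3, we reduce either to a local relation or to the case $\xi=o$, $\eta\in\Gamma\setminus\{o\}$. In that case $[\eta\tau_2\eta^{-1},\tau_1]$ is trivial in $\Lambda$. Apply part 2 and conjugate by $(1e_1\ 2)(1e_2\ 3)$. This shows that $z=[y,x]$ is cheaply central, where $x=(1o\ 2)$ and $y=(1\eta\ 3)$.

Let $r=(2\ 4)$, which commutes with $y$. Conjugate the local relation $xrx=rxr$ by $y$. The result is $z^2xrx\approx z\,rxr$, so $z\approx1$. ∎

### Filling arbitrary words

**Lemma 10.** *A trivial $S_0$-word $W$ that omits one of the six sheets is cheap.*

*Proof.* Rename so that sheet 6 is omitted. The idea is to move every marked node to the root of its own spare sheet.

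Give each marked node $v$ in sheets $1,\dots,5$ a distinct spare sheet $\bar v$, of index $O(n)$. Using Lemma 4, define
$$a_t(v)=\begin{cases}(i\ \ \bar v)&\text{if }g_t(v)\text{ is the root }i,\\(\bar u\xi\ \ \bar v)&\text{if }g_t(v)=g_t(u)\xi .\end{cases}$$
Any $\xi\in\Gamma$ occurring here has length at most $n$. By Lemma 9(3), the choice of word for it does not matter.

Let $A_t$ be the product of the $a_t(v)$, with the parents at time $t$ to the right of their children. Factors of incomparable nodes commute cheaply: either they use disjoint sheets, or Lemma 9(4) applies. So all such orderings are cheaply equal.

Consider the letter $x=x_{t+1}$.

*Case $x=(i\ j)$.* Let $v,v'$ be at $i,j$ at time $t$. Put their factors at the right end. All other factors agree in $A_t$ and $A_{t+1}$. The local relation
$$(j\ \bar v)(i\ \bar v')\cdot(i\ j)(\bar v\ \bar v')=(i\ \bar v)(j\ \bar v')$$
gives $A_{t+1}\,x\,(\bar v\ \bar v')\approx A_t$.

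*Case $x=(i\xi\ j)$.* Let $u,v,v'$ be at $i,i\xi,j$ at time $t$. All three are marked. Put their factors at the right end. The local relation
$$(\bar u\xi\ \ \bar v')(j\ \bar v)(i\ \bar u)\cdot(i\xi\ \ j)(\bar v\ \bar v')=(\bar u\xi\ \ \bar v)(j\ \bar v')(i\ \bar u)$$
gives the same conclusion.

*Case $x=\gamma[i]$.* Let $u$ be at $i$, and put its factor at the right end. We have $(i\ \bar u)\gamma[i]\approx\gamma[\bar u](i\ \bar u)$. For each marked child $v$ of $u$, we have $(\bar u\,\gamma(\xi)\ \ \bar v)\,\gamma[\bar u]\approx\gamma[\bar u]\,(\bar u\xi\ \ \bar v)$. No other factor uses $\bar u$. So $A_{t+1}x\approx\gamma[\bar u]A_t$.

The transpositions $(\bar v\ \bar v')$ commute with the letters of $W$. Combining the $n$ steps gives
$$A_n\,W\,Y\approx\Big(\prod_vz_v[\bar v]\Big)A_0,$$
where $Y$ is a product of at most $n$ transpositions of spare sheets.

Since $W=1$, we have $A_n\approx A_0$, and every $z_v$ is trivial by (3). Lemma 9(3) now gives $WY\approx1$. So $Y$ is a trivial product of transpositions. The usual relations between transpositions, which are local, reduce it to the empty word in $O(n^2)$ steps. ∎

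**Lemma 11.** *Every trivial $S_0$-word $W$ is cheap.*

*Proof.* By Lemma 10, changing the scratch sheet in a word $(u\ j)$ is cheap.

Put $u_0=1e_1^{n+1}$ and $u_t=g_t(u_0)$. No $u_t$ is a root, so each $x_t$ is rigid on $u_{t-1}$. Also $u_n=u_0$. Choose a sheet $j_t$ that is not used by $x_t$ and does not contain $u_{t-1}$. Put $j_{n+1}=j_1$. Then
$$x_t\approx(u_t\ \ j_t)\,x_t\,(u_{t-1}\ \ j_t),$$
and, when $j_t\ne j_{t+1}$,
$$(u_t\ \ j_{t+1})(u_t\ \ j_t)\approx(j_t\ \ j_{t+1})(u_t\ \ j_{t+1}).$$
Both are true identities. With a common scratch sheet they use at most five sheets, so Lemma 10 applies. When $j_t=j_{t+1}$, the two swaps on the left cancel.

Read $(j\ j)$ as $1$. We conclude that $W$ is cheaply conjugate to $\prod_{t=n}^1(j_t\ j_{t+1})\,b_t$, where $b_t$ omits sheet $j_t$. Put $r_t=(j_t\ 6)$. Conjugating by $r_1$ gives
$$\prod_{t=n}^1\big(r_{t+1}(j_t\ j_{t+1})r_t\big)\big(r_tb_tr_t\big).$$
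The first bracket permutes the sheets and fixes sheet 6. The second omits sheet 6 after renaming. Apply Lemma 10. ∎

**Proposition 12.** *Every trivial word of $S$ is cheap. Hence $S$ is finitely presented and $\delta_S(n)\le T(Cn^C)^C$.*

*Proof.* Spell $p[u]$ as in (2). Changing the sheet $j$ there to $j'$ is cheap. Indeed $(u\ j')(u\ j)\approx(j\ j')(u\ j')$, and the last swap can be written without $j$, so that it commutes with $p[j]$.

We check that the moves of Lemma 5 are cheap.

For (M2), the word $b$ uses at most four sheets. Choose a sheet $j$ outside these that does not contain $u$. Lemma 11 gives $b\,(u\ j)\approx(b(u)\ j)\,b$, and $b$ commutes with $p[j]$.

For (M3), the first identity is immediate. For the second, write $q[v]=(v\ j)\,q[j]\,(v\ j)$, with $j$ containing neither node. The swap commutes with $p[u]$ by (M2). So does $q[j]$, once $p[u]$ is written without $j$.

For (M1), take (4) on sheet $j$ and conjugate by $(u\ j)$. Use (M2) on the branch factors and Lemma 11 on the leaf factors.

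Thus $W\approx b\prod_cp_c[c]$. If $W=1$, then all the $p_c$ and $b$ are trivial, as in Proposition 6. Apply Lemmas 9(1) and 11. ∎

## 5. The simple group

**Proof of Theorem A.** Put $G^*=[S,S]$. It contains $G[1]\cong G$, because $G\le[\Gamma,\Gamma]$.

*Finite index.* The image of $S_0$ in the abelianization of $S$ is finite, since it is generated by finitely many involutions and quotients of the abelianization of $\Gamma$. Modulo this image, (M1) says that the class of $p$ is the sum of the classes of $p|_\psi$ over branch letters $\psi$. So the quotient is an image of the cokernel of $1-\Phi$, where
$$\Phi=\Big(\sum_{a\in D}\varphi_a\Big)(1+\nu)$$
acts on the free abelian group on the generators of $P$. Since $\nu$ commutes with each $\varphi_a$ and $\nu^2=1$, we have $\Phi^2\equiv0\pmod2$. Thus $\det(1-\Phi)$ is odd, and the cokernel is finite.

So $G^*$ has finite index in $S$. Propositions 6 and 12 give finite presentability, (a) and (b).

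*A normal generator.* Let $z_0$ be the 3-cycle of sheets $(1\ 2\ 3)$. Its normal closure in $S$ contains the alternating group on the six sheets. Given two basic generators, that group conjugates the first onto sheets not used by the second. So the quotient is abelian, and the normal closure is $G^*$.

Every basic generator is conjugate to one on sheets 4 and 5. So the centralizer of $z_0$ meets every coset of $G^*$. Any conjugation of $z_0$ in $S$ can therefore be done in $G^*$, with a bounded change in the $S$-length of the conjugator. In particular, $z_0$ normally generates $G^*$ within $G^*$.

*Simplicity and (c).* Let $g\ne1$ in $G^*$ have length $n$. By Proposition 6 it moves a node $v$ of polynomial size. If $v\xi$ is unmarked, Lemma 4 shows that $g$ maps its cone into the cone at $g(v\xi)=g(v)\xi'$, for some letter $\xi'$. The two cones are disjoint unless $v\xi$ is a prefix of $g(v)$, or $g(v)\xi'$ is a prefix of $v$. Altogether only $O(n)$ letters $\xi$ are excluded. So there is a node $u$ of polynomial size whose cone $g$ moves off itself.

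Take five children of $u$ with letters in $E$. Let $a,b\in G^*$ be 3-cycles of their cones that have exactly one cone in common. The element $ga^{-1}g^{-1}$ commutes with $a$ and $b$, so
$$[[a,g],b]=[a,b].$$
The left side is a product of four conjugates of $g^{\pm1}$. The right side is a 3-cycle of cones in one sheet. Three swaps and a permutation of the sheets conjugate it to $z_0$.

Hence $z_0$ is a product of four conjugates of $g^{\pm1}$ by elements of $G^*$ of polynomial length. Each generator of $G^*$ is a fixed product of conjugates of $z_0^{\pm1}$. So $G^*$ is simple and (c) holds. ∎

**Proof of Corollary B.** One direction is Theorem A with $T$ polynomial. Conversely, let $H$ be finitely presented and simple, with $\delta_H$ and $\sigma_H$ polynomially bounded. Then $\mathrm{WP}(H)\in$ NP, with van Kampen diagrams as certificates. To certify $g\ne1$, give a short product of conjugates of $g^{\pm1}$, together with a certificate that it equals a fixed nontrivial generator. So $\mathrm{WP}(H)\in$ coNP. Both bounds pass to finitely generated subgroups. ∎

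**Proof of Corollary C.** Let $L\subseteq\{0,1\}^*$ be decidable. Let $G_L$ have the generators of $P_{\{0,1\}}$, but only the relators $\rho_w$ with $w\in L$. By the proof of Lemma 2, Dehn's algorithm runs in polynomial time with oracle $L$, and $\rho_w=1$ in $G_L$ iff $w\in L$. Apply Theorem A(a) to $G_L$. ∎

The same groups show that P = NP ∩ coNP iff every finitely presented simple group with polynomially bounded $\delta$ and $\sigma$ has word problem in P.

## 6. Monoids

We prove Theorem D. The notation of this section is its own, apart from that of Lemma 1.

**Construction.** Let $Q_D$ be the monoid with generators $l,r,y,z_3,z_4$ and $a^{(i)}$, for $a\in D$ and $1\le i\le4$. Its relations are $\lambda_{3,w}=\lambda_{4,w}$ for $w\in D^*$, where
$$\lambda_{i,w}=l\;\tilde w^{(1)}\,y\,w^{(2)}\,z_i\,w^{(i)}\,r$$
and $\tilde w$ is the reverse of $w$. The rules $\lambda_{3,w}\to\lambda_{4,w}$ do not overlap, preserve length, and remove a letter $z_3$. So they solve the word problem in polynomial time.

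The substitution $\varphi_a$ given by $y\mapsto a^{(1)}ya^{(2)}$ and $z_i\mapsto z_ia^{(i)}$ sends $\lambda_{i,w}$ to $\lambda_{i,aw}$. As before, $\Gamma=M\times(Q_{\mathbb Z}\rtimes\mathbb Z)$ is finitely generated and contains every $Q_D$ with $D\subset\mathbb Z$.

Take new generators $b,q$ and a zero. Consider the following relations.

**(N1)** All relations of $\Gamma\times\Gamma$; and $q\,(g_1,g_2)\,b$ equals $1$ if $g_1=g_2$, and $0$ otherwise.

Write the two sides of these relations in disjoint alphabets and apply Lemma 1. This gives $D$ and homomorphisms $\pi_3,\pi_4$ such that (N1) consists exactly of the relations $\pi_3(w)=\pi_4(w)$ with $w$ valid. A relation of length $n$ arises with $|w|\le T(Cn^C)^C$.

Put $Q=Q_D$ and $H=\Gamma\times\Gamma\times Q$. Let $\iota:Q\to\Gamma$ be the inclusion. Take generators $\psi$ and $\bar\psi$ for each $\psi$ in
$$E=\{t_0,t_1,t_2,p_1,p_2,\iota,\theta\}\cup\{\varphi_a:a\in D\}.$$
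Barring a word reverses it and bars its letters. Write binary words in $t_0,t_1$. The shape of $\lambda_{i,w}$ allows a substitution $\theta$ with
$$\theta(\lambda_{i,w})=\overline{\beta(w)\beta_0t_2}\cdot\alpha_0\alpha(w)t_2\cdot\pi_i(w).\tag{5}$$
For $h=(g_1,g_2,x)\in H$ put
$$h|_{t_i}=1,\quad h|_{p_i}=(g_i,1,1),\quad h|_\iota=(\iota(x),1,1),\quad h|_{\varphi_a}=(1,1,\varphi_a(x)),\quad h|_\theta=\theta(x).$$
Let $N$ be the monoid with zero presented by the relations of $H$, (N1), and the following.

**(N2)** $h\psi=\psi\,h|_\psi$ and $\bar\psi h=h|_\psi\,\bar\psi$. Also $\bar\psi\chi$ equals $1$ if $\psi=\chi$, and $0$ otherwise.

**(N3)** $qp_i=q$ and $\bar p_ib=b$, while $q\psi=\bar\psi b=0$ for the other $\psi\in E$. Also $qx=q$ and $xb=b$ for $x\in Q$.

By the last part of (N2), the first two factors of (5) multiply to $1$ if $w$ is valid, and to $0$ otherwise.

**Nontriviality.** We act by partial maps on $(\Gamma^2\sqcup E)^*$.

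- $\psi$ prepends $\psi$, and $b$ prepends $(1,1)$.
- $\bar\psi$ deletes an initial $\psi$. In addition, $\bar p_i$ replaces an initial $(k_1,k_2)$ by $(k_i,1)$.
- $q$ deletes a prefix consisting of a word in $p_1,p_2$ followed by a letter $(k,k)$.
- $h=(g_1,g_2,x)$ fixes the empty word, multiplies an initial letter of $\Gamma^2$ on the left by $(g_1,g_2)$, and sends $\psi U$ to $\psi\,h|_\psi(U)$.

The maps are undefined in all other cases. The letters occurring in (5) act without reference to $\theta$. They satisfy (N1) and the relations for $\bar t_it_j$. So $\theta$ respects the relations of $Q$, and by induction on length $H$ acts. The relations (N2) and (N3) are checked on the first letter. Hence $0\ne1$ in $N$.

**Finite presentation.** Keep the zero relations, the commutation of generators of $\Gamma^2$ with generators of $Q$, the relations (N2) and (N3) for generators, and the single relation $\lambda_{3,\varepsilon}=\lambda_{4,\varepsilon}$.

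These give $\bar\psi x\psi=x|_\psi$ for words $x$ of $Q$. Surrounding the single relation by nested pairs $\bar\varphi_a,\varphi_a$ yields $\lambda_{3,w}=\lambda_{4,w}$. One more pair $\bar\theta,\theta$ yields $\pi_3(w)=\pi_4(w)$ when $w$ is valid. Both derivations have length polynomial in $|w|$. So $N$ is finitely presented.

**Normal forms.** Call $\psi$ and $gb$ *pushes*, and $\bar\psi$ and $qg$ *pops*, where $g\in\Gamma^2$. A *normal form* is an expression $UhV$, with $U$ a sequence of pushes, $h\in H$, and $V$ a sequence of pops. We claim that a generator times a normal form reduces to a normal form or to $0$.

This is clear for pushes. A letter of $\Gamma^2$ moves right until it is absorbed. A letter $q$, or a letter $\bar\psi$ with $\psi\ne\theta$, is either resolved against $U$ by (N1)–(N3), or reaches $h$ and contributes a pop. These cases cover all letters that occur in words $\theta(x)$.

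The letter $\bar\theta$ behaves in the same way, except that on reaching $h$ it leaves a word $\theta(x)$, which we have already handled. Finally, a letter of $Q$ passes through the initial pushes $\varphi_a$. It is then absorbed, or becomes a word in letters already handled. This proves the claim.

Reduce a word of length $n$ in this way from right to left. No step creates a letter $\varphi_a$ or $\bar\varphi_a$. Each original $Q$-letter crosses each of these at most once, so it grows to length $O(n)$. It is converted by $\theta$ or $\iota$ at most once, and no other step lengthens the word. So all lengths are $O(n^2)$, and the reduction takes polynomial time with oracle $\mathrm{WP}(M)$.

**Separation.** Each pop has a right inverse, which we call a *key*. The key of $\bar\psi$ is $\psi$. The pop $q(g_1,g_2)$ has the two keys $p_i\,(1,g_i)\,b$. Given two distinct pops, one of them has a key that the other sends to $0$:

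- for $\bar\psi$ and $\bar\chi$, use $\psi$;
- for $qg$ and $qg'$, choose $i$ with $g_i\ne g_i'$;
- for $qg$ and $\bar\psi$, choose $i$ with $p_i\ne\psi$.

Every pop also sends $t_0$ or $t_1$ to $0$. The mirror statements hold for pushes.

Any normal form can be multiplied to $1$: remove $U$ and $V$ with keys, and then apply a key to the pop $qh$. So to separate two distinct normal forms, it suffices to send one to $0$ while the other remains a normal form.

If $V\ne V'$, cancel their common suffix with keys. If both still have a last pop, use a separating key. If only one does, use $t_0$ or $t_1$. The case $U\ne U'$ is symmetric. Otherwise cancel $U$ and $V$, leaving $h\ne h'$. If their $\Gamma^2$-parts differ, then $qh$ and $qh'$ are distinct pops. If not, first replace them by $\bar\iota h\iota$ and $\bar\iota h'\iota$.

All these multipliers have polynomial length, which proves (c′). Since $0\ne1$, distinct normal forms represent distinct nonzero elements. So $M$ embeds in $N$, and (a) holds.

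Two words that are equal in $N$ are joined, through their normal forms, by polynomially many of the original defining relations, each of polynomial length. With the derivations above, this proves (b).

Finally, a congruence that identifies two distinct elements identifies $0$ and $1$, so it is universal. ∎

Our bound on the Dehn function uses certificates for both equality and inequality in $G$. We leave open whether $\mathrm{WP}(G)\in$ NP alone gives a finitely presented simple overgroup with polynomial Dehn function.

## References

[B1] J.-C. Birget, Circuits, coNP-completeness, and the groups of Richard Thompson, *Internat. J. Algebra Comput.* 16 (2006).

[B2] J.-C. Birget, The $\mathcal R$- and $\mathcal L$-orders of the Thompson–Higman monoid $M_{k,1}$ and their complexity, arXiv, December 2008.

[B3] J.-C. Birget, The word problem of the Brin–Thompson group is coNP-complete, *J. Algebra* 553 (2020).

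[BBMZ] J. Belk, C. Bleak, F. Matucci, M. C. B. Zaremsky, Progress around the Boone–Higman conjecture, arXiv:2306.16356.

[BCS] J. Burillo, S. Cleary, M. I. Stein, Metrics and embeddings of generalizations of Thompson's group $F$, *Trans. Amer. Math. Soc.* 353 (2001).

[BDH] G. Baumslag, E. Dyer, A. Heller, The topology of discrete groups, *J. Pure Appl. Algebra* 16 (1980).

[BH] W. W. Boone, G. Higman, An algebraic characterization of groups with soluble word problem, *J. Austral. Math. Soc.* 18 (1974).

[BORS] J.-C. Birget, A. Yu. Olshanskii, E. Rips, M. V. Sapir, Isoperimetric functions of groups and computational complexity of the word problem, *Ann. of Math.* 156 (2002).

[CMU] A. J. Cain, V. Maltcev, A. Umar, A countable family of finitely presented infinite congruence-free monoids, arXiv:1304.4687.

[G] V. S. Guba, The Dehn function of Richard Thompson's group $F$ is quadratic, *Invent. Math.* 163 (2006).

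[H] G. Higman, Subgroups of finitely presented groups, *Proc. Roy. Soc. London Ser. A* 262 (1961).

[LS] R. C. Lyndon, P. E. Schupp, *Combinatorial Group Theory*, Springer, 1977, Chapters IV and V.

[Ma] V. Maltcev, Finite semigroups embed in finitely presented congruence-free monoids, arXiv:1301.5336.

[N] V. Nekrashevych, Cuntz–Pimsner algebras of group actions, *J. Operator Theory* 52 (2004).

[O1] OpenAI, Finite algebraic envelopes and the Boone–Higman conjecture, preprint, September 2026, github.com/openai/math.

[O2] OpenAI, Simple $F_\infty$ overgroups of groups with decidable word problem, preprint, September 2026, github.com/openai/math.

[Z] M. C. B. Zaremsky, Finitely presented simple groups with at least exponential Dehn function, arXiv:2305.15176.
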